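\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}

\begin{document}

\title{No local collapsing and steady solitons for K\"ahler-Ricci flows with a cusp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a theorem of Hamilton-Tian type for the complete K\"ahler-Ricci flow on the complement of a smooth divisor. The initial metric is collapsed, so Perelman's non-collapsing theorem does not apply. At any point of a subvariety which meets the divisor and is contracted at the singular time $T$, we show that the flow is nevertheless non-collapsed at the scale $T-t$, for $t$ outside a set of logarithmic density zero. The rescaled flows subconverge, away from a singular set of codimension four, to a steady gradient K\"ahler-Ricci soliton which is not Ricci-flat. No symmetry, curvature bound or stability is assumed. The main tool is an entropy inequality for general Ricci flows, in which a heat flow of $1$-forms takes the place of a collapsed circle.
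\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Consider the K\"ahler-Ricci flow
\begin{align}\label{krf}
\frac{\partial\omega_t}{\partial t}=-\Ric(\omega_t).
\end{align}
On a Fano manifold, with $[\omega_0]$ proportional to $c_1$, the Hamilton-Tian conjecture describes its singularity: the rescaled metrics subconverge to a shrinking K\"ahler-Ricci soliton (KR soliton), smooth outside a set of codimension $4$. This was proved by Tian-Zhang in low dimensions \cite{TZ}, and by Chen-Wang \cite{CW} and Bamler \cite{Ba0} in general. Wang-Zhu \cite{WZ} showed that the limit does not depend on $\omega_0$ when its automorphism group is reductive, and Han-Li \cite{HL} removed this assumption. For recent analogues at other finite time singularities of compact flows, see Jian-Song \cite{JS}.

All of these results rest on Perelman's non-collapsing theorem \cite{Pe}. That theorem is lost as soon as the manifold is replaced by a pair $(X,D)$ with reduced boundary. The natural metrics on $X\setminus D$ have a cusp along $D$, and their $\mu$-entropy is $-\infty$. Such metrics also appear when the flow starts from a current with divisorial singularities \cite{DGL}.

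In complex dimension one the singularity of a cusp flow is well understood. The curvature grows like $(T-t)^{-2}$ and the model is the cigar, a \emph{steady} soliton. This is due to King (formally), Daskalopoulos-Hamilton, Daskalopoulos-del Pino and Daskalopoulos-Sesum \cite{Ki,DH,DP,DS}. In higher dimensions, Lott-Zhang \cite{LZ} computed the singular time and showed that the singularity has Type II if the K\"ahler class tends to zero. They asked which rescaling limits can arise, and whether they are steady solitons. The basic difficulty is to obtain a non-collapsed limit at all, since the conjugate heat kernel based near the singularity comes from deeper and deeper in the cusp.

In this paper we obtain such limits in every dimension. Let $X$ be a compact K\"ahler manifold of dimension $n$, let $D=\{s=0\}$ be a non-empty smooth divisor, and put $M=X\setminus D$. Choose a Hermitian metric on $\mathcal O(D)$ such that $\ell=-\log|s|^2\ge2$.

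\begin{defi}\label{cusp}
A cusp metric with parameter $a>0$ is a K\"ahler metric on $M$ of the form
$$\omega_0=\eta+\ddb\varphi_0,\qquad \varphi_0=\psi_0-2a\log\ell,$$
where $\eta$ is a K\"ahler form on $X$, $\psi_0\in C^\infty(X)$, and $\eta+\ddb\psi_0$ restricts to a K\"ahler form on $D$.
\end{defi}

By \cite[Theorem 1.1]{LZ}, the complete solution of (\ref{krf}) starting at $\omega_0$ exists, with bounded curvature on compact time intervals, exactly as long as $\alpha_t=[\eta]+2\pi t\,c_1(K_X+D)$ is a K\"ahler class. Throughout, we assume that the singular time $T$ is finite and that $\alpha_T$ contains a smooth semipositive form. The second condition is automatic if $X$ is projective and $[\eta]$ is the class of an $\mathbb R$-divisor, by the base point free theorem \cite[Theorem 3.9.1]{BCHM} for $(X,(1-\epsilon)D)$. We write
$$\tau=T-t,\qquad b=a+T,\qquad g(t)=2\omega_t(\cdot,J\cdot).$$
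Then $\partial_tg=-2\Ric(g)$. The Laplacian of $g$ is $\tr_{\omega_t}\ddb$, and its scalar curvature is $R=\tr_{\omega_t}\Ric(\omega_t)$.

\begin{defi}
An irreducible subvariety $F\subset X$ of positive dimension is called a vanishing subvariety if $F\not\subset D$, $F\cap D\ne\emptyset$ and $\alpha_T\cdot[\eta]^{\dim F-1}\cdot F=0$.
\end{defi}

We say that $E\subset[0,T)$ has \emph{logarithmic density zero} if
$$\int_{E\cap[0,t]}\frac{dr}{T-r}=o(|\log\tau|)\quad\text{as }t\to T.$$
Our first result determines the pointed Nash entropy $\N_{x,t}$ (see Section 1) at all scales, up to a bounded error.

\begin{theo}\label{thmA}
Let $F$ be a vanishing subvariety and $x\in F\setminus D$. There are a constant $C$ and a set $E$ of logarithmic density zero such that
\begin{align}\label{profile}
\Big|\N_{x,t}(\sigma)+\frac12\log\Big(1+\frac{\sigma}{\tau^2}\Big)\Big|\le C,\qquad\forall~t\notin E,~0<\sigma\le t.
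\end{align}
Moreover, $\tau^2R(x,t)\to2(a+T)$ as $t\to T$, $t\notin E$.
\end{theo}

Thus the flow is non-collapsed at the scale $R(x,t)^{-1/2}$ and at no much larger scale. The next result is the analogue of the Hamilton-Tian conjecture.

\begin{theo}\label{thmB}
Let $x$ and $E$ be as above, and let $t_i\to T$, $t_i\notin E$. After passing to a subsequence, the flows
$$g_i(r)=\tau_i^{-2}g(t_i+\tau_i^2r),\qquad r\le0,\quad\tau_i=T-t_i,$$
based at $(x,0)$, converge in Bamler's $\mathbb F$-sense to an ancient metric flow $\mathcal X$. Its singular set has parabolic Minkowski codimension at least $4$, and the convergence is smooth on the regular part $\mathcal R$. The flow on $\mathcal R$ is a steady gradient KR soliton:
\begin{align}\label{soliton}
\Ric+\nabla^2f=0,\qquad R+|\nabla f|^2=2(a+T).
\end{align}
Furthermore $\sup_{\mathcal R}R=2(a+T)$. In particular, the limit is not Ricci-flat.
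\end{theo}

The theorems apply at every point of $M$ if $-(K_X+D)$ is ample and $[\eta]$ is proportional to it, for example on $\mathbb C^n=\mathbb CP^n\setminus\mathbb CP^{n-1}$. They also apply to fibrations and to birational contractions (Remark \ref{examples}). In the log Fano case, non-collapsing holds with no exceptional set of times.

\begin{theo}\label{thmC}
Suppose that $\alpha_T=0$. For every $\delta\in(0,1]$ there are $C$ and $t_\delta<T$ such that, for all $x\in M$ and $t\ge t_\delta$,
$$R(x,t)\ge\frac{\delta}{\tau^2}\quad\Longrightarrow\quad\N_{x,t}(\tau^2)\ge-\log\big(1+\tau\ell(x)\big)-C.$$
\end{theo}

Let us explain the mechanism. At time $0$, the conjugate heat kernel based at $(x,t)$ lies in the region $\ell\approx1/\tau$, where the cusp has width $\tau$. Hence $\N_{x,t}(t)\ge\log\tau-C$, and Perelman's monotonicity gives nothing better at smaller scales. One has to recover the whole loss $\log\tau$, up to a bounded error, between the scales $1$ and $\tau$. This is done by the following inequality, which does not involve K\"ahler geometry.

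\begin{theo}\label{thmD}
Let $(M^m,g(\cdot))$ be a complete Ricci flow on $[t-\sigma_1,t]$, with bounded curvature and curvature derivatives, and with $R\ge-\Lambda/\sigma_1$. Let $Z$ be a family of $1$-forms with bounded derivatives such that
\begin{align}\label{oneform}
\partial_tZ=\Delta Z-\Ric(Z),\qquad|Z|\le\Lambda.
\end{align}
Let $\nu_\sigma$ be the conjugate heat kernel measure at time $t-\sigma$ based at $(x,t)$, and put
$$d(\sigma)^2=\inf_\zeta\int_M|Z-d\zeta|^2d\nu_\sigma,$$
where $\zeta$ runs over the functions which are bounded together with all their derivatives. Then $d$ is non-decreasing. If $d(\sigma_0)\ge\delta>0$ for some $\sigma_0\le\sigma_1$, then
$$\N_{x,t}(\sigma_1)\le\N_{x,t}(\sigma_0)-\frac12\log\frac{\sigma_1}{\sigma_0}+C(m,\Lambda,\delta).$$
\end{theo}

The coefficient $\frac12$ is sharp, as $S^1\times\mathbb R^{m-1}$ shows. For flows with a local torus symmetry, dimensionally reduced forms of Perelman's functionals were used by Lott \cite{Lo}. Theorem \ref{thmD} requires no symmetry, and its constant does not depend on a curvature bound.

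We do not know whether the set $E$ can be removed from Theorems \ref{thmA} and \ref{thmB}, nor whether the limit is unique. Also, we rescale by the scalar curvature, whereas the limits considered in \cite{LZ} are normalized by the maximum of the full curvature. See Remark \ref{open}.

Section 1 collects the facts about conjugate heat kernels that we use, and Section 2 proves Theorem \ref{thmD}. In Section 3 we determine the K\"ahler potential on a vanishing subvariety up to a bounded error. In Section 4 this is used to locate the conjugate heat kernel in the cusp. Theorems \ref{thmA} and \ref{thmB} are proved in Section 5, and Theorem \ref{thmC} in Section 6.

\section{Conjugate heat kernels and $\mathbb F$-limits}

Let $(M^m,g(\cdot))$ be a complete Ricci flow whose curvature and curvature derivatives are bounded on compact time intervals. Put $\Box=\partial_t-\Delta$. For a fixed base point $(x,t)$, write the conjugate heat kernel measure as
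$$d\nu_\sigma=K(x,t;\cdot,t-\sigma)\,dg(t-\sigma)=(4\pi\sigma)^{-m/2}e^{-k}dg(t-\sigma).$$
Functions and tensors integrated against $\nu_\sigma$ are evaluated at time $t-\sigma$. The kernel satisfies Gaussian bounds \cite{CTY}. Hence, if $w$ and its derivatives grow at most exponentially,
\begin{align}\label{duhamel}
w(x,t)=\int w\,d\nu_\sigma+\int_0^\sigma\!\!\int\Box w\,d\nu_{\sigma'}d\sigma'.
\end{align}
For a time-dependent tensor $A$ we use the space-time norm
$$[A]_\sigma^2=2\int_0^\sigma\!\!\int|A|^2d\nu_{\sigma'}d\sigma'.$$
The Poincar\'e inequality of Hein-Naber \cite{HN} says that
\begin{align}\label{poincare}
{\rm Var}_{\nu_\sigma}(w)\le2\sigma\int|\nabla w|^2d\nu_\sigma.
\end{align}
Set $S=\Ric+\nabla^2k$, and define
$$\N_{x,t}(\sigma)=\int k\,d\nu_\sigma-\frac m2,\qquad\F(\sigma)=\int(R+|\nabla k|^2)d\nu_\sigma=\int\tr\,S\,d\nu_\sigma.$$
Perelman's formulas \cite{Pe,CTY,Ba1} give $\N_{x,t}(0^+)=0$ and
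\begin{align}\label{perelman}
\N_{x,t}'=\F-\frac m{2\sigma}\le0,\qquad\F'=-2\int|S|^2d\nu_\sigma.
\end{align}
In particular $\int R\,d\nu_\sigma\le m/(2\sigma)$.

We also need Bamler's compactness and structure theory; see \cite{Ba2} and \cite[Theorems 2.3--2.5]{Ba3}. The extension to complete flows with bounded curvature on compact time intervals is in \cite[Appendix A]{Ba4}.

\begin{theo}[Bamler]\label{bamler}
Let $(M_i^m,g_i(r))$, $r\in(-T_i,0]$, be such flows, with $T_i\to\infty$ and $\N_{x_i,0}(1)\ge-C$. Then a subsequence, equipped with the conjugate heat kernels based at $(x_i,0)$, $\mathbb F$-converges to a metric flow with a conjugate heat flow $\nu$. For negative times, the limit is the union of a smooth Ricci flow spacetime $\mathcal R$ and a singular set of parabolic Minkowski dimension at most $m-2$. Each slice of $\mathcal R$ is connected and has full measure. The metrics and the kernels converge smoothly on $\mathcal R$, where the limit kernel is positive.
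\end{theo}

\section{Entropy and the heat flow of $1$-forms}

In this section we prove Theorem \ref{thmD}. We identify $1$-forms with vector fields, and $C$ denotes constants depending only on $m,\Lambda,\delta$. Call a function \emph{admissible} if it is bounded together with all its derivatives.

The heat flow preserves admissible functions, and if $\Box\zeta=0$ then $d\zeta$ solves the equation in (\ref{oneform}). Every solution $Y$ of that equation satisfies $\Box|Y|^2=-2|\nabla Y|^2$. So for $\sigma'<\sigma$,
\begin{align}\label{energy}
\int|Z-d\zeta|^2d\nu_\sigma=\int|Z-d\zeta|^2d\nu_{\sigma'}+2\int_{\sigma'}^\sigma\!\!\int|\nabla Z-\nabla^2\zeta|^2d\nu_\rho\,d\rho.
\end{align}
Thus $d$ is non-decreasing, and $d\le\Lambda$. Since $\nabla^2\zeta$ is symmetric, letting $\sigma'\to0$ also gives
\begin{align}\label{alt}
d(\sigma)\ge[{\rm Alt}\,\nabla Z]_\sigma,
\end{align}
where ${\rm Alt}$ denotes the antisymmetric part.

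At a point of differentiability of $d^2$ put $\epsilon(\sigma)^2=\sigma\,(d^2)'(\sigma)$. Then
\begin{align}\label{summable}
\int_{\sigma_0}^{\sigma_1}\epsilon^2\,\frac{d\sigma}\sigma\le\Lambda^2.
\end{align}

\begin{lem}\label{divfree}
Let $\sigma\in(\sigma_0,\sigma_1)$ be a point of differentiability of $d^2$. There is a vector field $Y\in W^{1,2}_{loc}$ on the slice $t-\sigma$ such that $\int\langle Y,\nabla\xi\rangle d\nu_\sigma=0$ for all $\xi\in C_c^\infty(M)$, and
$$2\sigma\int|\nabla Y|^2d\nu_\sigma\le\epsilon^2,\qquad\nu_\sigma\{|Y|<\delta/2\}\le8\delta^{-2}\epsilon^2.$$
\end{lem}

\begin{proof}
Choose admissible $\zeta_j$ with $\int|Z-d\zeta_j|^2d\nu_\sigma\le d(\sigma)^2+j^{-2}$, and evolve them by the heat equation. Apply (\ref{energy}) with $\sigma'=\sigma-1/j$. We find $\rho_j\in[\sigma-1/j,\sigma]$ such that $Y_j=(Z-d\zeta_j)(t-\rho_j)$ satisfies
$$2\int|\nabla Y_j|^2d\nu_{\rho_j}\le(d^2)'(\sigma)+o(1),\qquad d(\rho_j)^2\le\int|Y_j|^2d\nu_{\rho_j}\le d(\rho_j)^2+o(1).$$
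By the second property, $Y_j$ almost minimizes the norm among the fields $Y_j-\lambda\nabla\xi$, $\lambda\in\mathbb R$. Hence $\int\langle Y_j,\nabla\xi\rangle d\nu_{\rho_j}\to0$ for each $\xi\in C_c^\infty(M)$. A subsequence converges to some $Y$ weakly in $W^{1,2}_{loc}$ and almost everywhere. This gives the first two assertions.

The last one is trivial if $\epsilon^2>\delta^2/8$. Otherwise, (\ref{poincare}) shows that the variance of $|Y_j|$ is at most $\epsilon^2+o(1)$. Since $\int|Y_j|^2d\nu_{\rho_j}\ge\delta^2$, the mean of $|Y_j|$ is at least $0.9\,\delta$ for large $j$. Chebyshev's inequality and Fatou's lemma finish the proof.
\end{proof}

The field $Y$ allows us to drop one dimension in the inequality $\F^2\le m\int|S|^2d\nu_\sigma$.

\begin{lem}\label{drop}
For $\sigma$ as in Lemma \ref{divfree},
$$\F(\sigma)\le(m-1+C\epsilon^2)^{1/2}\Big(\int|S|^2d\nu_\sigma\Big)^{1/2}+\frac{C\epsilon^2}\sigma.$$
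\end{lem}

\begin{proof}
For a smooth compactly supported vector field $e$, commuting derivatives gives
$$\nabla_j(\nabla_ie_i-k_ie_i)=(\nabla_i\nabla_je_i-k_i\nabla_je_i)-S_{ij}e_i.$$
Pair this with $Y_j$, where $j$ is now a tensor index, and integrate. The left side contributes zero, so
\begin{align}\label{bochner}
\int S(e,Y)\,d\nu_\sigma=-\int\nabla_iY_j\,\nabla_je_i\,d\nu_\sigma.
\end{align}
By approximation this holds for compactly supported $e\in W^{1,2}$. We want to take
$$e=\frac{Y}{\max(|Y|^2,\delta^2/4)}.$$
This field satisfies $|e|\le2/\delta$, $|e||Y|\le1$ and $|\nabla e|\le4\delta^{-2}|\nabla Y|$. As $S$ and $\nabla Y$ lie in $L^2(\nu_\sigma)$, multiplying by cut-off functions with gradient tending to zero shows that (\ref{bochner}) holds for this $e$. Therefore
$$\Big|\int S(e,Y)\,d\nu_\sigma\Big|\le\frac{C\epsilon^2}\sigma.$$

Where $|Y|\ge\delta/2$, the tensor $e\otimes Y$ is an orthogonal projection of rank one. Elsewhere it is such a projection times a number in $[0,1]$. By Lemma \ref{divfree},
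$$\int|g-e\otimes Y|^2d\nu_\sigma\le m-1+C\epsilon^2.$$
Now write $\tr\,S=\langle S,g-e\otimes Y\rangle+S(e,Y)$ and use the Cauchy-Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Put $p=2\sigma\F$ and $q^2=4\sigma^2\int|S|^2d\nu_\sigma$. By (\ref{perelman}), $\sigma p'=p-q^2$. Lemma \ref{drop} gives $2p\le m-1+q^2+C\epsilon^2$. Thus, for almost every $\sigma\in(\sigma_0,\sigma_1)$,
$$p-(m-1)\le-\sigma p'+C\epsilon^2.$$
We have $p(\sigma_0)\le m$ and $p(\sigma_1)\ge-2\Lambda$. Together with (\ref{summable}), this yields
$$\int_{\sigma_0}^{\sigma_1}\big(p-(m-1)\big)\frac{d\sigma}\sigma\le C.$$
Since $2\sigma\N_{x,t}'=p-m$, the theorem follows.
\end{proof}

Suppose that the flow is K\"ahler and that $\Box w$ is constant. Then $Z=Jdw$ solves the equation in (\ref{oneform}), and $|{\rm Alt}\,\nabla Z|=|(\nabla^2w)^{1,1}|$. Here $(\nabla^2w)^{1,1}$ is the $J$-invariant part of the Hessian. So (\ref{alt}) becomes
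\begin{align}\label{alt2}
d(\sigma)\ge[(\nabla^2w)^{1,1}]_\sigma\qquad\text{for }Z=Jdw.
\end{align}

\section{$C^0$-estimate on a vanishing subvariety}

We return to the flow (\ref{krf}). From now on, constants may depend on $\omega_0$ and $F$, but not on $t$.

Let $\Theta$ be the curvature form of $\mathcal O(D)$, so that $\ddb\ell=\Theta$ on $M$. Fix a smooth semipositive form $\chi_T\in\alpha_T$, and put
$$\chi_t=\frac\tau T\eta+\frac tT\chi_T.$$
Choose a smooth volume form $\Omega$ on $X$ with $\Ric(\Omega)-\Theta=(\eta-\chi_T)/T$. Then $\omega_t=\chi_t+\ddb\varphi$, where
\begin{align}\label{ma}
\dot\varphi=\log\frac{|s|^2\omega_t^n}{\Omega},\qquad\varphi(0)=\varphi_0.
\end{align}

We use two results of Lott-Zhang \cite{LZ}: their bounds for the potential flow, and the preservation of standard spatial asymptotics. In our notation they give the following.
\begin{itemize}
\item[(L1)] For $t_1<T$, on $M\times[0,t_1]$ the metrics $\omega_t$ are uniformly equivalent to $\omega_0$. The functions $\varphi+2(a+t)\log\ell$ and $\dot\varphi+2\log\ell$ are bounded there, together with all their derivatives.
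\item[(L2)] For each $t<T$, the metric $\omega_t$ is asymptotic near $D$ to the product of a metric on $D$ and the cusp $2(a+t)\sqrt{-1}dz\wedge d\bar z/(|z|\log|z|^2)^2$. In particular, as $\ell\to\infty$,
$$|\nabla\log\ell|^2\to\frac1{2(a+t)},\qquad\Delta\log\ell\to-\frac1{2(a+t)}.$$
\end{itemize}
The derivatives of $\log\ell$ are bounded with respect to $\omega_0$. By the maximum principle, $R\ge-C$ on $M\times[0,T)$. Put
$$L=L(x,t)=\log\big(\ell(x)+\tau^{-1}\big).$$

\begin{lem}\label{barriers}
On $M\times[0,T)$,
$$-2(a+t)L-C\le\varphi\le-2(a+t)\log\ell+C.$$
\end{lem}

\begin{proof}
Let $\psi=\varphi+2(a+t)\log\ell$. Choose $C_0$ such that $\chi_t-2(a+t)\ddb\log\ell\le C_0\omega_0$ for all $t$. The volume forms $\omega_0^n$ and $\Omega/(|s|^2\ell^2)$ are uniformly equivalent. Using $\log\det A\le\tr A-n$, we get
$$\dot\psi\le C+\tr_{C_0\omega_0}\omega_t-n\le C+\tr_{C_0\omega_0}\ddb\psi.$$
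By (L1), $\psi$ is bounded on compact time intervals. The maximum principle for the fixed metric $C_0\omega_0$ gives $\psi\le C$.

For the lower bound, choose $A>0$ with $4bT\,\Theta\le A\eta$, and let $\ell'=\ell+A/\tau$. Then
$$\underline\omega:=\chi_t-2(a+t)\ddb\log\ell'\ge\frac{\tau}{2T}\eta+\frac{2a}{\ell'^2}\sqrt{-1}\partial\ell\wedge\bar\partial\ell.$$
Since $D$ is smooth, $|s|^2(1+|\partial\ell|^2_\eta)$ has a positive lower bound. Hence $|s|^2\underline\omega^n\ge c\,\tau^n\ell'^{-2}\Omega$ for some $c>0$. Set
$$\underline\varphi=-2(a+t)\log\ell'+\int_0^t\log\big(c(T-r)^n\big)dr-C_1,$$
with $C_1$ so large that $\underline\varphi(0)\le\varphi_0$. As $\ell'$ increases with $t$, we have $\partial_t\underline\varphi\le\log(|s|^2\underline\omega^n/\Omega)$. Therefore
$$\partial_t(\underline\varphi-\varphi)\le\log\frac{\underline\omega^n}{\omega_t^n}\le\Delta(\underline\varphi-\varphi).$$
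The difference is bounded on compact time intervals, so $\underline\varphi\le\varphi$. The integral in $\underline\varphi$ is bounded, and the lemma is proved.
\end{proof}

Following \cite{LZ,Zh}, consider the functions
$$u=\tau\dot\varphi+\varphi,\qquad v=t\dot\varphi-\varphi.$$
Differentiating (\ref{ma}) gives
\begin{align}\label{uv}
\partial_tu=-\tau R,\qquad\Box u=-n+\tr_{\omega_t}\chi_T,\qquad\Box v=n-\tr_{\omega_t}\eta.
\end{align}

\begin{prop}\label{c0}
Let $F$ be a vanishing subvariety. Uniformly on $(F\setminus D)\times[0,T)$,
$$\varphi=-2(a+t)L+O(1),\qquad u=-2bL+O(1).$$
\end{prop}

\begin{proof}
Let $\tilde F\to F$ be a resolution, equipped with a K\"ahler form $\tilde\eta\ge\eta/T$. The pull-back of $\chi_T$ is semipositive, and its integral against $\eta^{\dim F-1}$ is zero. Hence it vanishes. So $\varphi/\tau$, which is bounded above, extends to an $\tilde\eta$-plurisubharmonic function on $\tilde F$. By the uniform integrability theorem \cite{Ti}, there are $\gamma>0$ and $C$ with
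$$\int_{\tilde F}\exp\Big(\frac\gamma\tau\big(\sup_{\tilde F}\varphi-\varphi\big)\Big)\tilde\eta^{\dim F}\le C.$$
The section $s$ has a zero on $\tilde F$, so the set $\{\ell\ge1/\tau\}$ has volume at least $C^{-1}e^{-C/\tau}$. It therefore contains a point outside $D$ at which $\varphi\ge\sup_{\tilde F}\varphi-C$. By Lemma \ref{barriers},
$$\sup_F\varphi\le2(a+t)\log\tau+C.$$
Together with the two bounds in that lemma, this proves the estimate for $\varphi$.

For $t\le T/2$, the estimate for $u$ follows from (L1). For $t\ge T/2$, note that
$$\frac{\partial(\varphi/\tau)}{\partial(1/\tau)}=u,\qquad\partial_tu\le C.$$
Compare $u$ with its averages, in the variable $1/\tau$, over $[1/\tau,2/\tau]$ and over $[1/(2\tau),1/\tau]$. We obtain
$$2\varphi(T-\tau/2)-\varphi(t)-C\le u(t)\le2\varphi(t)-\varphi(T-2\tau)+C.$$
The function $L$ changes by at most $\log2$ when $\tau$ is doubled, and $a+t=b-\tau$. So both sides are $-2bL+O(1)$.
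\end{proof}

\section{Location of the conjugate heat kernel}

Let $h$ be the solution of
$$\Box h=0,\qquad h(\cdot,0)=-2b\log\ell$$
given by the heat kernel. By (L1) and parabolic estimates, $h+2b\log\ell$ is bounded with all its derivatives on compact time intervals. Since $\Box|\nabla h|^2\le0$, we have $|\nabla h|\le C$ on $M\times[0,T)$.

\begin{prop}\label{location}
Uniformly on $(F\setminus D)\times[0,T)$, we have $h=-2bL+O(1)$.
\end{prop}

\begin{proof}
Fix a base point $(x,t)$ with $x\in F\setminus D$. Then $h(x,t)=-2bI$, where $I=\int\log\ell\,d\nu_t$. Recall that $\nu_t$ lives on the initial slice.

We have $\Box u\ge-n$ and $u(\cdot,0)=-2b\log\ell+O(1)$. So (\ref{duhamel}) gives $u(x,t)\ge-2bI-C$. By Proposition \ref{c0}, $I\ge L-C$.

For the opposite bound, choose $C_2>0$ with $\Theta\le C_2\eta$. Then $\Box(\ell-C_2v)\ge-C_2n$ by (\ref{uv}). Hence
$$\ell(x)-C_2v(x,t)\ge\int(\ell+C_2\varphi_0)\,d\nu_t-C\ge\frac12\int\ell\,d\nu_t-C.$$
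By Proposition \ref{c0}, $\dot\varphi=(u-\varphi)/\tau=-2L+O(1/\tau)$ at $(x,t)$. Thus $|v(x,t)|\le C(L+1/\tau)\le Ce^L$, and so $\int\ell\,d\nu_t\le Ce^L$. Jensen's inequality gives $I\le L+C$.
\end{proof}

We draw two consequences. The first bounds the loss of entropy caused by the cusp.

\begin{lem}\label{initial}
For $x\in F\setminus D$ and $t>T/2$, we have $\N_{x,t}(t)\ge-L(x,t)-C$.
\end{lem}

\begin{proof}
The unit ball of $g(0)$ about a point $z$ has volume at least $c/\ell(z)$. So the heat kernel upper bound of \cite{CTY} on $[0,T/2]$ gives $K(z,T/2;\cdot,0)\le C\ell(z)$. By the reproduction formula, $K=K(x,t;\cdot,0)$ is the average of these kernels with respect to $\nu_{t-T/2}$. The function $K\mapsto K\log K$ is convex. Hence
$$\int K\log K\,dg(0)\le\int\log(C\ell)\,d\nu_{t-T/2}=-\frac{h(x,t)}{2b}+O(1)\le L+C.$$
Finally, $\N_{x,t}(t)=-\int K\log K\,dg(0)-n\log(4\pi t)-n$.
\end{proof}

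The second is a sharp bound for the gradient of $h$.

\begin{lem}\label{gradient}
Fix $x\in F\setminus D$. For $t>T/2$ let $G(t)=\int|\nabla h|^2d\nu_\tau$, where the kernel is based at $(x,t)$. Then $\limsup_{t\to T}G(t)\le2b$.
\end{lem}

\begin{proof}
Fix $t_1<T$. The function $h_1=h+2b\log\ell$ vanishes at time $0$ and satisfies $\Box h_1=-2b\Delta\log\ell$. By (L2), the right side tends to $b/(a+r)$ as $\ell\to\infty$, at each time $r$. The Gaussian bounds and (\ref{duhamel}) show that $h_1(\cdot,t_1)$ tends to a constant as $\ell\to\infty$. Its second derivatives are bounded, so its gradient tends to zero. By (L2) again,
\begin{align}\label{atinfinity}
|\nabla h|^2(\cdot,t_1)\to\frac{2b^2}{a+t_1}\qquad\text{as }\ell\to\infty.
\end{align}

The mean of $h(\cdot,t_1)$ with respect to $\nu_{t-t_1}$ is $h(x,t)$. It tends to $-\infty$ as $t\to T$, by Proposition \ref{location}. The variance stays bounded, by (\ref{poincare}). Hence the $\nu_{t-t_1}$-measure of each compact subset of $M$ tends to zero. Since $\Box|\nabla h|^2\le0$, we get from (\ref{atinfinity})
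$$\limsup_{t\to T}G(t)\le\lim_{t\to T}\int|\nabla h|^2d\nu_{t-t_1}=\frac{2b^2}{a+t_1}.$$
Now let $t_1\to T$.
\end{proof}

\section{Proofs of Theorem \ref{thmA} and Theorem \ref{thmB}}

Fix $x\in F\setminus D$. All kernels are based at $(x,t)$ with $t>T/2$. In this section $\tau=T-t$ refers to the base time, and is a constant inside the norms $[\,\cdot\,]_\sigma$.

\subsection{The soliton equation at most times}
We have
$$\Box|\nabla h|^2=-2|\nabla^2h|^2,\qquad\Box R=2|\Ric|^2,\qquad\Box\Delta h=2\langle\Ric,\nabla^2h\rangle.$$
Let $[\cdot,\cdot]_\sigma$ be the inner product of the norm $[\,\cdot\,]_\sigma$. By (\ref{duhamel}),
\begin{align}
[\nabla^2h]_\sigma^2&=\int|\nabla h|^2d\nu_\sigma-|\nabla h|^2(x,t),\label{id1}\\
[\Ric]_\sigma^2&=R(x,t)-\int R\,d\nu_\sigma,\label{id2}\\
[\Ric,\nabla^2h]_\sigma&=\Delta h(x,t)-\int\Delta h\,d\nu_\sigma.\label{id3}
\end{align}
From (\ref{perelman}), $R\ge-C$ and $|\nabla h|\le C$, we also have
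\begin{align}\label{small}
-C\le\int R\,d\nu_\sigma\le\frac n\sigma,\qquad\Big|\int\Delta h\,d\nu_\sigma\Big|=\Big|\int\langle\nabla h,\nabla k\rangle d\nu_\sigma\Big|\le\frac C{\sqrt\sigma}.
\end{align}

\begin{prop}\label{good}
There is a set $E$ of logarithmic density zero such that, as $t\to T$ with $t\notin E$,
$$[\nabla^2h+\tau\Ric]_\tau\to0,\qquad|\nabla h|(x,t)\to0,\qquad\tau^2R(x,t)\to2b.$$
\end{prop}

\begin{proof}
Define
$$Q(t)=2b+2\tau\Delta h(x,t)+\tau^2R(x,t).$$
Take $\sigma=\tau$ in (\ref{id1})--(\ref{small}) and expand the square. This gives
\begin{align}\label{square}
[\nabla^2h+\tau\Ric]_\tau^2+|\nabla h|^2(x,t)+\big(2b-G(t)\big)=Q(t)+O(\sqrt\tau).
\end{align}
By Lemma \ref{gradient}, $\liminf_{t\to T}Q\ge0$.

On the other hand, $Q$ is a total derivative. In the variable $y=-\log\tau$ we have $\partial_yh=\tau\Delta h$ and $\partial_yu=-\tau^2R$. Hence
$$Q=\frac{d}{dy}\big(2by+2h(x,t)-u(x,t)\big).$$
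By Propositions \ref{c0} and \ref{location}, both $u(x,t)$ and $h(x,t)$ equal $-2by+O(1)$. So the expression in parentheses is bounded. It follows that $\int^y|Q|\,dy=o(y)$. Consequently $Q\to0$ outside a set $E$ of density zero in $y$.

For $t\notin E$, (\ref{square}) and Lemma \ref{gradient} give the first two limits, and also $G(t)\to2b$. Then $[\nabla^2h]^2_\tau\to2b$ by (\ref{id1}). Therefore $\tau^2[\Ric]_\tau^2\to2b$, and (\ref{id2}), (\ref{small}) give the third limit.
\end{proof}

\subsection{Non-collapsing}

\begin{proof}[Proof of Theorem \ref{thmA}]
The limit of $\tau^2R(x,t)$ is in Proposition \ref{good}. To prove (\ref{profile}) we may add an initial interval to $E$, and so assume that $t$ is close to $T$.

Put $Z=Jdh$ and $\sigma_0=(2n/b)\tau^2\le\tau$. By (\ref{id2}), (\ref{small}) and Proposition \ref{good},
$$\tau^2[\Ric]_{\sigma_0}^2\ge2b-\frac b2-o(1).$$
The Ricci tensor is $J$-invariant. So (\ref{alt2}) implies that
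$$d(\sigma_0)\ge\tau[\Ric]_{\sigma_0}-[\nabla^2h+\tau\Ric]_{\sigma_0}\ge\sqrt b.$$
For $\sigma\in[\sigma_0,t]$, apply Theorem \ref{thmD} on $[\sigma_0,\sigma]$ and on $[\sigma,t]$. Since $\N_{x,t}\le0$,
$$\N_{x,t}(t)+\frac12\log\frac t\sigma-C\le\N_{x,t}(\sigma)\le-\frac12\log\frac\sigma{\sigma_0}+C.$$
By Lemma \ref{initial},
\begin{align}\label{top}
\N_{x,t}(t)\ge\log\tau-C.
\end{align}
This proves (\ref{profile}) for $\sigma\ge\sigma_0$. For $\sigma\le\sigma_0$ we have $-C\le\N_{x,t}(\sigma_0)\le\N_{x,t}(\sigma)\le0$.
\end{proof}

The curvature at $(x,t)$ might a priori concentrate on scales much smaller than $\tau$, and then be invisible in the limit. A second application of Theorem \ref{thmD} excludes this.

\begin{lem}\label{nonconcentration}
For every $\theta>0$ there is $\kappa>0$ such that
$$\limsup_{t\to T,~t\notin E}\ \sup_{\sigma\le\kappa\tau^2}\int|\nabla h|^2d\nu_\sigma\le\theta.$$
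\end{lem}

\begin{proof}
Suppose that $[(\nabla^2h)^{1,1}]^2_{\kappa\tau^2}\ge\theta$. By (\ref{alt2}) and Theorem \ref{thmD},
$$\N_{x,t}(t)\le-\frac12\log\frac{t}{\kappa\tau^2}+C(\theta).$$
This contradicts (\ref{top}) if $\kappa=\kappa(\theta)$ is small. For such $\kappa$ we thus have $[(\nabla^2h)^{1,1}]^2_{\kappa\tau^2}<\theta$. The other component of $\nabla^2h$ is a component of $\nabla^2h+\tau\Ric$, so its norm tends to zero. The lemma follows from (\ref{id1}) and $|\nabla h|(x,t)\to0$.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Theorem \ref{thmA}, the flows $g_i$ satisfy $\N_{x,0}(1)\ge-C$. They are defined for $r\ge-t_i/\tau_i^2$. So Theorem \ref{bamler} gives the limit $\mathcal X$ and the smooth convergence on $\mathcal R$. After passing to a further subsequence, the complex structures converge to a parallel complex structure on $\mathcal R$.

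The functions
$$f_i(\cdot,r)=\tau_i^{-1}\big(h(\cdot,t_i+\tau_i^2r)-h(x,t_i)\big)$$
solve the heat equation of $g_i$, and $|\nabla f_i|_{g_i}=|\nabla h|_g\le C$. They have mean zero with respect to the conjugate heat kernel. By (\ref{poincare}), their variance at time $r$ is at most $C|r|$. The limit kernel is positive on $\mathcal R$, so the $f_i$ are bounded on compact subsets of $\mathcal R$. Hence a subsequence converges smoothly to a function $f$.

The norm of $\nabla^2f_i+\Ric(g_i)$ over $[-1/\tau_i,0]$, computed with $g_i$, equals $[\nabla^2h+\tau_i\Ric]_{\tau_i}$. By Proposition \ref{good} it tends to zero. Thus $\Ric+\nabla^2f=0$ on $\mathcal R$. The slices of $\mathcal R$ are connected, so Hamilton's identity shows that $R+|\nabla f|^2$ is a function $c(r)$ of time.

To find $c$, combine (\ref{id1}), (\ref{id2}) and Proposition \ref{good}. Uniformly for $\sigma\le\tau$,
$$\int(\tau^2R+|\nabla h|^2)\,d\nu_\sigma=\tau^2R(x,t)+|\nabla h|^2(x,t)+[\nabla^2h]_\sigma^2-\tau^2[\Ric]_\sigma^2=2b+o(1).$$
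The functions $|\nabla f_i|$ are bounded. The functions $R(g_i)$ are bounded in the space-time $L^2$-norm, because $\tau^2[\Ric]^2_\tau$ is bounded. Since $\mathcal R$ has full measure, the last identity passes to the limit after integration over any compact interval of negative times. Hence $c\equiv2b$, which proves (\ref{soliton}).

Finally, Lemma \ref{nonconcentration} and Fatou's lemma show that the mean of $|\nabla f|^2$ over the slice at time $r$ tends to $0$ as $r\to0$. So the mean of $R$ tends to $2b$. As $R\le2b$, we conclude that $\sup_{\mathcal R}R=2b$.
\end{proof}

\section{The log Fano case and further remarks}

\begin{proof}[Proof of Theorem \ref{thmC}]
Here $\chi_T=0$, and $X$ itself is a vanishing subvariety. By (\ref{uv}), $\Box u=-n$. So $|\nabla u|\le C$ by the maximum principle, and $Z=Jdu$ satisfies (\ref{oneform}).

At any time $r$ we have $\ddb u=\omega_r-(T-r)\Ric(\omega_r)$. In Riemannian terms, $(\nabla^2u)^{1,1}=\frac12g-(T-r)\Ric$. Consequently
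$$2|(\nabla^2u)^{1,1}|^2=n-2(T-r)R+2(T-r)^2|\Ric|^2=n+\Box\big((T-r)^2R\big).$$
Integrate this against the kernel based at $(x,t)$. By (\ref{alt2}) and (\ref{perelman}),
$$d(\sigma)^2\ge n\sigma+\tau^2R(x,t)-(\tau+\sigma)^2\int R\,d\nu_\sigma\ge\delta-\frac{n(\tau+\sigma)^2}{\sigma}.$$
Take $\sigma_0=8n\tau^2/\delta$. If $t$ is close to $T$, then $\sigma_0\le\tau$, and so $d(\sigma_0)^2\ge\delta/2$. Theorem \ref{thmD} and Lemma \ref{initial} now give
$$\N_{x,t}(\tau^2)\ge\N_{x,t}(\sigma_0)\ge\N_{x,t}(t)-\log\tau-C\ge-\log\big(1+\tau\ell(x)\big)-C.\qedhere$$
\end{proof}

\begin{rem}\label{examples}\rm
Theorems \ref{thmA} and \ref{thmB} do not require the volume to tend to zero. Let $n\ge3$, and let $X$ be the blow-up of a compact K\"ahler manifold $X_0$ at a point of a smooth divisor $D_0$. Let $D$ be the proper transform of $D_0$, and $F$ the exceptional divisor. Then $K_X+D$ is the pull-back of $K_{X_0}+D_0$ plus $(n-2)F$. Take $[\eta]$ to be the pull-back of a K\"ahler class minus $2\pi\epsilon[F]$, with $\epsilon$ small. Then $T=\epsilon/(n-2)$, the class $\alpha_T$ is the pull-back of a K\"ahler class, and $F$ is a vanishing subvariety. So the contraction of $F$ is modelled on a steady soliton at every point of $F\setminus D$.

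Similarly, the theorems apply to every fibre of a projective bundle with a hyperplane subbundle removed, provided that the fibres are initially small enough.
\end{rem}

\begin{rem}\label{open}\rm
Three questions remain open here. The first is whether Theorems \ref{thmA} and \ref{thmB} hold with $E=\emptyset$; for $n=1$ compare \cite{DH,DS}. The second is the analogue of the problem treated in \cite{WZ,HL}: is the steady soliton independent of the sequence $t_i$ and, up to scaling, of the initial metric in the given class? The third concerns normal crossing divisors. There several circles collapse at once, and the argument above accounts for only one of them.
\end{rem}

\end{document}
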